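\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\sd}{\mathsf d}
\newcommand{\si}{\mathsf i}
\newcommand{\sj}{\mathsf j}
\newcommand{\one}{\mathbf 1}
\newcommand{\CLE}{\mathrm{CLE}}
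\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{\textsc{Locality and the Ising energy field}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The spin field of the critical planar Ising model converges to a random distribution. It has long been open whether the energy field can also be realised as one, either by renormalising it on the lattice or by building it from the limiting interfaces. We show that it cannot, as soon as the field is required to be \emph{local}.

On the lattice, we prove a quantitative decoupling estimate for products of bounded, spin-flip invariant functions of short range. It implies that any limit of local renormalisations of the energy is independent of both the magnetisation field and the interfaces.

In the continuum, we show that every random distribution which is a local function of nested $\CLE_3$, or of the magnetisation field up to sign, is deterministic. No moment, stationarity or scaling assumption is made. This answers, for local fields, a question raised by Garban and Kupiainen. We also deduce that the scaling limit has no non-trivial absolutely continuous Gibbs perturbation that respects the spin-flip symmetry.
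\end{abstract}

\tableofcontents

\section{Introduction}

The conformal field theory of the critical planar Ising model has three primary fields: the identity, the spin and the energy. On $\delta\Z^2$ the last two are represented by
\[
\delta^{-1/8}\sigma_x \qquad\text{and}\qquad \delta^{-1}\big(\sigma_x\sigma_y-\tfrac{\sqrt2}{2}\big),\quad x\sim y,
\]
and their correlations at distinct points converge as $\delta\to0$ \cite{HS13,CHI21}. For the spin more is true: it converges to a random distribution $\Phi$, the magnetisation field \cite{CGN15}. The interfaces between opposite spins converge to a nested conformal loop ensemble $\Gamma$ with $\kappa=3$ \cite{BH19}, from which $\Phi$ has recently been reconstructed \cite{CGS26}.

No such realisation is known for the energy. Its two-point function $|x-y|^{-2}$ is not locally integrable, but this does not settle the matter. Gaussian multiplicative chaos exists beyond its $L^2$ phase. Even a Gaussian random distribution can have covariance $|x-y|^{-2}$ off the diagonal, since the logarithmic Fourier transform of this kernel becomes positive after adding a polynomial. Garban and Kupiainen \cite[\S1.2]{GK25} describe the existence of the energy field as a long-standing question. They single out two possible routes: a renormalisation of the lattice energy which removes its white noise part, and a construction from $\CLE_3$. They also give the strongest evidence so far that both must fail. They prove that the near-critical scaling limits are singular with respect to the critical one, in the topology of FK crossings. This speaks against a field which has exponential moments and whose exponential tilts produce the near-critical model.

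To prove non-existence one has to say what an energy field is. We ask for a single property, \emph{locality}: the field in an open set should be a function of the interfaces in that set, or of the spins there up to a global sign. We take this point of view from Chevyrev and Ferrucci \cite{CF26}, who show that fractional Brownian motion with $H\le 1/4$ has no local square-integrable L\'evy area. Instead of examining approximations, they split an arbitrary candidate along finer and finer partitions, and find that locality forces a term of infinite variance, the divergence being logarithmic at $H=1/4$. For scale-invariant lifts they remove the moment assumption by means of a maximal correlation bound between distant intervals; see \cite{Han26} for the general case. The Ising energy sits at the same logarithmic borderline, and we carry out this programme for it, first on the lattice and then in the continuum.

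\paragraph{Lattice functionals.}
Our main estimate, Theorem~\ref{thm:lattice}, concerns products $\psi$ of spin-flip invariant functions of short range, each bounded by one. The basic example is $\psi=e^{iX}$, where $X$ is a sum of local terms of arbitrary size. We show that the spins on a macroscopic grid reveal almost nothing about $\psi$, uniformly in $\psi$.

The Wiener chaos expansion of \cite{CF26} is not available here. We replace it by the martingale obtained by conditioning $\psi$ on finer and finer grids. If this martingale has variance $w$ after $m$ steps, then the $m$-th step has contributed at least a constant times $w^2/m$. The martingale is bounded and the harmonic series diverges, so $w$ must be small at the start. The factor $1/m$ comes from a Poincar\'e inequality with logarithmic constant (Proposition~\ref{prop:poincare}), and this is where the exponent of the energy enters. We prove the inequality by erasing the configuration with a bounded number of rounds of local updates. The inputs are the correlation inequality of Ding, Song and Sun \cite{DSS23} and the mixing rate estimates of Duminil-Copin and Manolescu \cite{DCM22}.

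\paragraph{Continuum fields.}
In Theorem~\ref{thm:main} we close both of the routes above for local fields. Every local field of $(\Phi,\Gamma)$ is deterministic, and every limit of local lattice renormalisations is independent of $(\Phi,\Gamma)$. Since the energy is correlated with pairs of spins, neither can be the energy field. Unlike the argument of \cite{GK25}, ours assumes no integrability and no relation with the near-critical model, and it excludes all symmetric local fields at once. We make no claim about non-local functions of $\Gamma$. Corollary~\ref{cor:gibbs} draws the consequence for Gibbs perturbations.

For noises, that is, under independence between disjoint regions, the absence of local fields is what Tsirelson calls blackness \cite{Tsi04}; critical percolation is an example \cite{SS11}. The use of multiplicative functionals in place of moment assumptions is familiar from that theory. Our result is an analogue for a model with long-range dependence.

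\paragraph{Notation.}
From now on $|x|$ is the supremum norm in the plane, and distances and diameters refer to it. We write $\Lambda_n(x)=\{y\in\Z^2:|y-x|\le n\}$ and $\Lambda_n=\Lambda_n(0)$, and $\partial D$ for the outer vertex boundary of $D\subset\Z^2$. The unique critical Ising measure on $\Z^2$ is $\P$. For finite $D$, the heat-bath kernel $H_D$ resamples the spins in $D$ given all the others, and $\sigma^D$ is the result of applying it to $\sigma$. For complex random variables, $\Cov(f,g)=\E[f\bar g]-\E f\,\E\bar g$ and $\Var f=\Cov(f,f)$. The constants $c,C>0$ may change from line to line, and in Section~\ref{sec:lattice} they are universal unless indicated.

\section{Multiplicative functionals on the lattice}\label{sec:lattice}

\begin{defn}[Multiplicative functional]
A function $f$ of the spins is \emph{even} if $f(-\sigma)=f(\sigma)$. A \emph{multiplicative functional of range $r$} in a finite set $\Lambda\subset\Z^2$ is a finite product of even complex-valued functions, each of modulus at most one and depending only on a subset of $\Lambda$ of diameter at most $r$.
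\end{defn}

\begin{defn}[Grid]
Let $1\le r\le L$ be integers and $s\in\Z^2$. The \emph{grid} of mesh $L$, thickness $r$ and offset $s$ is the complement in $\Z^2$ of the squares $s+Ly+[r,L)^2$, $y\in\Z^2$. These squares are its \emph{cells}. We write $\cG^r_{L,s}$ for the sigma-algebra generated by the spins on the grid.
\end{defn}

By the Markov property, the cells are conditionally independent given the grid. Note also that a set of diameter at most $r$ meets at most one cell.

\begin{thm}\label{thm:lattice}
There is a constant $C$ with the following property. Let $0\le j<k\le n$ be integers, let $L=16^k$, and let $\psi$ be a multiplicative functional of range $16^j$ in $\Lambda_{16^n}$. Then
\[
\frac1{L^2}\sum_{s\in[0,L)^2}\Var\big(\E[\psi\mid\cG^1_{L,s}]\big)\le C\Big(\log\frac{n-j+2}{n-k+2}\Big)^{-1}.
\]
\end{thm}

\begin{rem}
The right-hand side tends to zero when the mesh is comparable with the size of the box and the range is much smaller. The average over $s$ is necessary, because $\psi$ could be a function of the spins on one particular grid.
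\end{rem}

\subsection{Two mixing estimates}

Let $\Q$ be the critical FK-Ising measure on $\Z^2$. Under the Edwards--Sokal coupling, $\P$ is obtained by giving independent uniform signs to the clusters of $\omega\sim\Q$; see \cite{Gri06}.

The first estimate says that distant boundary conditions have a bounded effect, even when an arbitrary set of spins is pinned in between. The bound on the surface tension which underlies it is close to one used for the random field Ising model in \cite[\S5]{DHX23}.

\begin{lem}\label{lem:pin}
For every $\kappa\ge1$ there is $C_\kappa$ such that the following holds. Let $\ell\ge1$, let $A\subset\Z^2$ have diameter at most $\kappa\ell$, let $V=\{x:\dist(x,A)\le\ell\}$, and let $S\subset V\setminus A$. Then, for all configurations $\eta$ and all $\alpha\in\{\pm1\}^A$,
\[
C_\kappa^{-1}\le\frac{\P(\sigma_A=\alpha\mid\sigma=\eta\text{ on }S\cup V^c)}{\P(\sigma_A=\alpha\mid\sigma=\eta\text{ on }S)}\le C_\kappa .
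\]
\end{lem}

\begin{proof}
Fix the spins on $S$. Let $Z(\alpha,\tau)$ be the partition function in $V$ with spins $\alpha$ on $A$ and $\tau$ on $\partial V$. The FKG lattice condition is preserved by taking marginals \cite{KR80}, so $\log Z$ is supermodular. Hence
\[
g(\alpha,\tau)=\log\frac{Z(\alpha,\tau)Z(-,-)}{Z(\alpha,-)Z(-,\tau)}
\]
is non-decreasing in both arguments, and $0\le g\le\cT:=g(+,+)$. Given $\tau$, the law of $\sigma_A$ is proportional to $Z(\alpha,-)e^{g(\alpha,\tau)}$. So the laws for any two values of $\tau$ differ by a factor of at most $e^{2\cT}$. The denominator in the statement is an average of these laws, and it remains to bound $\cT$.

Contract $A$ to a vertex $a$ and $\partial V$ to a vertex $b$. The law of $(\sigma_a,\sigma_b)$ is proportional to $\exp(\frac14\cT\sigma_a\sigma_b+h_a\sigma_a+h_b\sigma_b)$ for some real $h_a,h_b$. After adding the external fields $-h_a$ at $a$ and $-h_b$ at $b$, the covariance of these two spins is $\tanh(\cT/4)$. By \cite[Corollary 1.3]{DSS23}, the covariance of two spins of a finite ferromagnet in an arbitrary field, with values in $[-\infty,\infty]$, is at most their correlation in zero field. Viewing the pinning as an infinite field, we get that $\tanh(\cT/4)$ is at most the FK probability that $a$ is connected to $b$, with nothing pinned.

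This probability is at most $1-c_\kappa$. For $\ell\le100$ this follows from finite energy. Otherwise, cover $\{x:\dist(x,A)=\lceil\ell/2\rceil\}$ by $O(\kappa^2)$ boxes $\Lambda_{\ell/10}(x_i)$ centred in that set. A path from $A$ to $\partial V$ must cross one of the annuli $\Lambda_{\ell/5}(x_i)\setminus\Lambda_{\ell/10}(x_i)$, all of which lie in $V\setminus A$. Each annulus is uncrossed with probability at least $c$, by the crossing estimates of \cite{DHN11}, which are uniform in the boundary conditions. We conclude by the FKG inequality.
\end{proof}

The second estimate plays the part of the Gebelein inequality in \cite{CF26}. It rests on two facts about $\Q$. First, if $b\ge2a$ and $u,v$ are bounded functions of the edges in $\Lambda_a$ and in $\Z^2\setminus\Lambda_b$ respectively, then
\begin{equation}\label{eq:rate}
|\Cov_\Q(u,v)|\le C\,\frac ab\,\|u\|_{L^1}\|v\|_{L^1}.
\end{equation}
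Indeed, by \cite[Theorem 1.6(ii),(v)]{DCM22} this holds with $\Delta(b)/\Delta(a)$ in place of $a/b$. Here $\Delta(R)$ is the difference between the wired and the free probability that an edge at the centre of $\Lambda_R$ is open. The asymptotics of the energy density under plus and free boundary conditions \cite{HS13}, together with monotonicity in the domain, show that $\Delta(R)$ is of order $1/R$. Second, there is $\epsilon>0$ such that
\begin{equation}\label{eq:fourFK}
\Q\big(\text{$\omega$ restricted to $\{a\le|x|\le b\}$ has two distinct crossing clusters}\big)\le C(a/b)^{1+\epsilon}.
\end{equation}
This event forces four alternating arms. Its probability is therefore at most $C(a/b)^\epsilon\Delta(b)/\Delta(a)$, by \cite[Theorem 1.6(iv)]{DCM22} and the quasi-multiplicativity of arm events \cite{CDH16}.

\begin{lem}\label{lem:even}
Let $r\ge1$ and $|x-y|\ge100r$. If $f$ and $g$ are even and depend only on $\Lambda_r(x)$ and $\Lambda_r(y)$ respectively, then
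\[
|\Cov(f,g)|\le C\Big(\frac r{|x-y|}\Big)^2\|f\|_{L^1}\|g\|_{L^1}.
\]
\end{lem}

\begin{proof}
Let $r_i=3r2^i$ and let $n\ge1$. Let $u,v$ be even functions of modulus at most one, depending on $\Lambda_{r_0}$ and on finitely many spins outside $\Lambda_{r_n}$ respectively. We first claim that
\begin{equation}\label{eq:oneball}
|\Cov(u,v)|\le C2^{-n}.
\end{equation}
Put $U=\E[u\mid\omega]$ and $V=\E[v\mid\omega]$. Let $\si$ be the first $i\ge0$ such that at most one cluster of $\omega|_{\Lambda_{r_i}}$ meets both $\Lambda_{r_0}$ and $\{|z|=r_i\}$. Let $\sj$ be the first $j\in\{0,\dots,n\}$ such that at most one cluster of $\omega|_{\Z^2\setminus\Lambda_{r_{n-j}}}$ meets both $\{|z|=r_{n-j}+1\}$ and $\Z^2\setminus\Lambda_{r_n}$, and set $\sj=n+1$ if there is none.

On $\{\si=i\}$, the partition of $\Lambda_{r_0}$ into clusters can be read off from $\omega|_{\Lambda_{r_i}}$. So $U\one_{\si=i}$ depends only on the edges in $\Lambda_{r_i}$. Likewise $V\one_{\sj=j}$, for $j\le n$, depends only on the edges outside $\Lambda_{r_{n-j}}$. By \eqref{eq:fourFK},
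\[
\Q(\si\ge i)\le C2^{-(1+\epsilon)i},\qquad\Q(\sj\ge j)\le C2^{-(1+\epsilon)j}.
\]
For $0<i<n$, the events $\{\si\ge i\}$ and $\{\sj\ge n-i\}$ depend on the inside of $\Lambda_{r_{i-1}}$ and the outside of $\Lambda_{r_{i+1}}$. So \eqref{eq:rate} and a union bound over $i$ give $\Q(\si+\sj\ge n)\le Cn2^{-(1+\epsilon)n}$. The same bound holds for independent copies of $\si$ and $\sj$. Decomposing according to $(\si,\sj)$ and applying \eqref{eq:rate} to the terms with $i+j<n$, we obtain
\[
|\Cov_\Q(U,V)|\le C\sum_{i+j<n}2^{i+j-n}\,2^{-(1+\epsilon)(i+j)}+Cn2^{-(1+\epsilon)n}\le C2^{-n}.
\]
Suppose now that at most one cluster of $\omega$ meets both $\Lambda_{r_0}$ and $\Z^2\setminus\Lambda_{r_n}$. Given $\omega$ and the sign of this cluster, $u$ and $v$ are independent. Their conditional means do not depend on that sign, because they are even. Thus $\E[u\bar v\mid\omega]=U\bar V$ in this case. In the opposite case $\si>n$, which has probability at most $C2^{-n}$. This proves \eqref{eq:oneball}.

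Now take $n$ maximal with $R:=r_n\le|x-y|/4$. Put $f_R=\E[f\mid\sigma_{\Lambda_R(x)^c}]-\E f$, and define $g_R$ in the same way around $y$. The function $u=\E[f\mid\sigma_{\Lambda_{2r}(x)^c}]$ is even and depends on $\Lambda_{3r}(x)$, and $|u|\le C\|f\|_{L^1}$ by Lemma~\ref{lem:pin}. Let $v=f_R/|f_R|$, with $0/0=0$. Then \eqref{eq:oneball} gives
\[
\|f_R\|_{L^1}=\Cov(f,v)=\Cov(u,v)\le C(r/R)\|f\|_{L^1},
\]
and similarly for $g_R$. By the Markov property, $\Cov(f,g)=\E[f_R\bar g_R]$. The functions $f_R$ and $g_R$ depend on boxes of radius $R+1$ at distance more than $R$ from each other. Hence $\E|f_Rg_R|\le C\|f_R\|_{L^1}\|g_R\|_{L^1}$ by Lemma~\ref{lem:pin}.
\end{proof}

\subsection{A Poincar\'e inequality}

We measure fluctuations multiplicatively. For $z,w\in\C\setminus\{0\}$ let
\[
\sd(z,w)=1\wedge\min\{|\zeta|:e^\zeta=z/w\}.
\]
This is a metric, it is invariant under multiplication, and
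\begin{equation}\label{eq:metric}
\sd(z,w)\le2|z/w-1|,\qquad\qquad |z-w|\le2\,\sd(z,w)\quad\text{if }|z|,|w|\le1.
\end{equation}
The \emph{influence} of a finite set $D$ on a nowhere vanishing function $\varphi$ is
\[
I_D(\varphi)=\E\big[\sd\big(\varphi(\sigma),\varphi(\sigma^D)\big)^2\big].
\]
If $D\subset D'$, then $I_D\le4I_{D'}$. To see this, take $\sigma^D$ and $\sigma^{D'}$ conditionally independent given $\sigma$. The pair $(\sigma^D,\sigma^{D'})$ has the same law as $(\sigma,\sigma^{D'})$, and the triangle inequality applies.

Given $\ell\ge1$ and $s\in\Z^2$, define \emph{tiles} and \emph{blocks}, indexed by $x\in\Z^2$, by
\begin{equation}\label{eq:tiles}
T_x=s+\ell x+[0,\ell)^2,\qquad B_x=\bigcup_{|y-x|\le1}T_y=\{z:\dist(z,T_x)\le\ell\}.
\end{equation}

\begin{prop}\label{prop:poincare}
Let $N\ge\ell$ and let $\varphi$ be a nowhere vanishing multiplicative functional of range $2\ell$ in $\Lambda_N$. Then
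\[
\Var\varphi\le C\log(2N/\ell)\sum_{x\in\Z^2}I_{B_x}(\varphi).
\]
\end{prop}

For general functions, the constant in such an inequality would be at least a power of $N/\ell$, as the magnetisation shows. The construction in the proof is similar in spirit to the preparation of Gibbs states by local circuits in \cite{BK19}.

\begin{proof}
Let $\cX$ be the set of $x$ such that $T_x$ meets $\Lambda_N$. Order $\cX$ first by the $16$ residue classes modulo $4\Z^2$, and then arbitrarily within each class. Put
\[
S_x=\bigcup_{y\in\cX,\ y\prec x}T_y,\qquad D_x=B_x\setminus S_x .
\]
Starting from $\sigma\sim\P$, we perform one step for each $x\in\cX$, in this order. If $\eta$ is the current configuration, step $x$ does the following:
\begin{enumerate}[label=(\roman*)]
\item it replaces the spins in $T_x$ by a sample from $\P(\sigma_{T_x}\in\cdot\mid\sigma=\eta\text{ on }S_x\cap B_x)$;
\item it then applies the heat-bath kernel in $D_x\setminus T_x$.
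\end{enumerate}
Each step uses its own independent auxiliary randomness. Let $K_x$ be the kernel of step $x$, and let $\hat\sigma$ be the final configuration. We record four properties.

\emph{Erasure.} The spins in $T_x$ are never changed after step $x$. They are chosen as a function of the spins in earlier tiles and of the auxiliary randomness. By induction, $\hat\sigma|_{\Lambda_N}$ is a function of the auxiliary randomness alone, so $\varphi(\hat\sigma)$ is independent of $\sigma$.

\emph{Symmetry.} Every $K_x$ commutes with the global spin flip.

\emph{Domination.} The kernel $H_{D_x}$ has the same description as $K_x$, except that in (i) one also conditions on the spins outside $B_x$. So Lemma~\ref{lem:pin}, with $A=T_x$ and $V=B_x$, gives $K_x(\eta,\cdot)\le CH_{D_x}(\eta,\cdot)$ for all $\eta$.

\emph{Finite propagation.} Step $x$ reads only $B_x\cup\partial B_x$ and writes only in $B_x$. So an earlier step $y$ can act directly on its input only if $|x-y|\le3$, and then $y$ belongs to an earlier class. A chain of such dependencies thus has at most $16$ members. Let $\theta_x$ be the ratio of the values of $\varphi$ after and before step $x$. It involves only the spins within distance $2\ell$ of $B_x$, which are written only by steps $y$ with $|y-x|\le4$. Therefore $\theta_x$ is determined by the auxiliary randomness of the steps with $|y-x|\le49$, and by the restriction of $\sigma$ to the tiles with $|y-x|\le51$. It is unchanged if all other steps are omitted.

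Omit those steps. By domination, and since heat-bath kernels preserve $\P$, the configuration before step $x$ then has law at most $C\P$. Using domination once more for step $x$ itself, we get
\begin{equation}\label{eq:increment}
\E[\sd(\theta_x,1)^2]\le CI_{D_x}(\varphi)\le CI_{B_x}(\varphi).
\end{equation}
Let $\zeta_x$ be the principal logarithm of $\theta_x$ if $\sd(\theta_x,1)<1$, and let $\zeta_x=0$ otherwise. Then $|\zeta_x|\le\sd(\theta_x,1)$. By symmetry and finite propagation, $\E[\zeta_x\mid\sigma]$ is an even function of the spins in a box of radius $52\ell$ around $T_x$. If $|x-y|$ exceeds a universal constant, then $\zeta_x$ and $\zeta_y$ are conditionally independent given $\sigma$, and Lemma~\ref{lem:even} applies to their conditional means. For the remaining pairs we use Cauchy--Schwarz. Altogether,
\[
|\Cov(\zeta_x,\zeta_y)|\le C(1+|x-y|)^{-2}\|\zeta_x\|_{L^2}\|\zeta_y\|_{L^2}.
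\]
Since $\sum_{y\in\cX}(1+|x-y|)^{-2}\le C\log(2N/\ell)$, it follows from \eqref{eq:increment} that
\begin{equation}\label{eq:varsum}
\Var\Big(\sum_{x\in\cX}\zeta_x\Big)\le C\log(2N/\ell)\sum_xI_{B_x}(\varphi).
\end{equation}

On the event that $\sd(\theta_x,1)<1$ for all $x$, we have $\varphi(\hat\sigma)=\varphi(\sigma)\exp(\sum_x\zeta_x)$. Hence $W=\varphi(\hat\sigma)\exp(-\sum_x\E\zeta_x)$ satisfies
\[
\E[\sd(\varphi(\sigma),W)^2]\le\sum_x\E[\sd(\theta_x,1)^2]+\Var\Big(\sum_x\zeta_x\Big).
\]
Let $\sigma'\sim\P$ be independent of everything else. By erasure, $(\sigma',W)$ has the same law as $(\sigma,W)$. So \eqref{eq:metric} and the triangle inequality give
\[
\Var\varphi=\tfrac12\E|\varphi(\sigma)-\varphi(\sigma')|^2\le8\,\E[\sd(\varphi(\sigma),W)^2].
\]
We conclude by \eqref{eq:increment} and \eqref{eq:varsum}.
\end{proof}

\subsection{Iteration over scales}

We next show that the influences are in turn controlled by the variance lost in passing to a coarser grid. For a cell $Q=z+[r,16\ell)^2$ of a grid of mesh $16\ell$, let $B(Q)=z+[7\ell,10\ell)^2$.

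\begin{lem}\label{lem:loss}
Let $\varphi$ be a nowhere vanishing multiplicative functional of range $2\ell$. Let $\cG$ be the sigma-algebra of a grid of mesh $16\ell$ and thickness $r\le\ell$, and suppose that no factor of $\varphi$ depends on two different cells. Then
\[
\Var\varphi-\Var\big(\E[\varphi\mid\cG]\big)\ge c\,\E|\varphi|^2\,\min\Big\{1,\sum_QI_{B(Q)}(\varphi)\Big\},
\]
where the sum runs over the cells.
\end{lem}

\begin{proof}
Group the factors as $\varphi=\Psi_0\prod_Q\Psi_Q$, where $\Psi_0$ depends only on the grid, and $\Psi_Q$ only on the grid and on $Q$. Put $m_Q=\E[\Psi_Q\mid\cG]$ and $v_Q=\Var(\Psi_Q\mid\cG)$. We claim that
\begin{equation}\label{eq:cell}
v_Q\ge c\,|m_Q|^2I_{B(Q)}(\varphi).
\end{equation}
We may assume that $m_Q\ne0$. Write $B=B(Q)$ and
\[
g(\sigma)=\E\big[\sd(\varphi(\sigma),\varphi(\sigma^B))^2\mid\sigma\big]=\E\big[\sd(\Psi_Q(\sigma),\Psi_Q(\sigma^B))^2\mid\sigma\big].
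\]
Given $\cG$, the configurations $\sigma$ and $\sigma^B$ have the same law. By the triangle inequality and \eqref{eq:metric},
\[
\E[g\mid\cG]\le4\,\E[\sd(\Psi_Q,m_Q)^2\mid\cG]\le16\,v_Q/|m_Q|^2.
\]
On the other hand, $g$ depends only on the $2\ell$-neighbourhood of $B$, and the $3\ell$-neighbourhood of $B$ lies in $Q$. So Lemma~\ref{lem:pin} gives $\E[g\mid\cG]\ge c\,\E g=cI_B(\varphi)$. This proves \eqref{eq:cell}.

Write $I=\sum_QI_{B(Q)}(\varphi)$. By the conditional independence of the cells,
\[
\E[|\varphi|^2\mid\cG]=|\Psi_0|^2\prod_Q(|m_Q|^2+v_Q)\ge\big|\E[\varphi\mid\cG]\big|^2(1+cI).
\]
Taking expectations, we get $\E|\varphi|^2-\E|\E[\varphi\mid\cG]|^2\ge\frac{cI}{1+cI}\E|\varphi|^2$, which implies the statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $r=16^j$ and $N=16^n$. For $\ell=16^i$ with $j\le i\le k$, put
\[
\psi_{\ell,s}=\E[\psi\mid\cG^r_{\ell,s}],\qquad w_i=\ell^{-2}\sum_{s\in[0,\ell)^2}\Var\psi_{\ell,s}.
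\]
Since $\cG^1_{L,s}\subset\cG^r_{L,s}$, it suffices to bound $w_k$.

We may assume that none of the $\psi_{\ell,s}$ vanishes anywhere. Indeed, replace each factor $f$ of $\psi$ by $(1-t)f+t$, with $t\in[0,1]$. Each of the finitely many values of the $\psi_{\ell,s}$ becomes a polynomial in $t$ which equals one at $t=1$. We can therefore let $t\to0$ while avoiding all their zeros.

Fix $i<k$ and $s$, and let $\varphi=\psi_{\ell,s}$. Every factor of $\psi$ depends on at most one cell of the grid of $\cG^r_{\ell,s}$. So $\varphi$ is the product of the factors of $\psi$ that depend only on the grid, and of one conditional expectation for each cell $q$. The latter is even, has modulus at most one, and depends only on the $r$-neighbourhood of $q$. Hence $\varphi$ is a multiplicative functional of range $2\ell$ in $\Lambda_{3N}$.

For $a\in\{0,\dots,15\}^2$, the grid of $\cG^r_{16\ell,s+\ell a}$ is contained in that of $\cG^r_{\ell,s}$. Its cells are at distance more than $r$ from one another, and every $q$ lies in one of them. So no factor of $\varphi$ depends on two of them, and Lemma~\ref{lem:loss} applies. As $a$ varies, the sets $B(Q)$ run through all the blocks $B_x$ of \eqref{eq:tiles}. Summing over $a$ and using Proposition~\ref{prop:poincare}, together with $\Var\varphi\le\E|\varphi|^2\le1$, we get
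\[
\sum_a\big(\Var\psi_{\ell,s}-\Var\psi_{16\ell,s+\ell a}\big)\ge c\,\E|\varphi|^2\min\Big\{1,\sum_xI_{B_x}(\varphi)\Big\}\ge\frac{c\,(\Var\psi_{\ell,s})^2}{n-i+1}.
\]
Averaging over $s\in[0,\ell)^2$ and applying Jensen's inequality gives
\[
w_i-w_{i+1}\ge\frac{c\,w_i^2}{n-i+1},\qquad j\le i<k.
\]
If $w_k=0$ there is nothing to prove. Otherwise $w_i\ge w_{i+1}>0$, so that $w_{i+1}^{-1}-w_i^{-1}\ge c/(n-i+1)$. Summing over $i$,
\[
\frac1{w_k}\ge c\sum_{m=n-k+2}^{n-j+1}\frac1m\ge c\log\frac{n-j+2}{n-k+2}.\qedhere
\]
\end{proof}

\section{Local fields of the scaling limit}\label{sec:continuum}

Let $\Omega$ be a bounded Jordan domain, and let $\P_\delta$ be the critical Ising model on its discretisation by $\delta\Z^2$, with plus boundary conditions. We identify $\delta\Z^2$ with $\Z^2$ when referring to Section~\ref{sec:lattice}, but measure all lengths in $\Omega$. Constants may now depend on $\Omega$ and on the compact sets and observables involved. By Lemma~\ref{lem:pin}, for every compact $K\subset\Omega$ and all small $\delta$,
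\begin{equation}\label{eq:density}
\P_\delta\le C\,\P\qquad\text{on events depending only on the spins in }K.
\end{equation}

The field $\Phi_\delta(f)=\delta^{15/8}\sum_xf(x)\sigma_x$ converges in law to a random distribution $\Phi$ \cite{CGN15}. The dual edges which separate opposite spins form a collection $\Gamma_\delta$ of loops, once we agree that where four of them meet, the two strands bend around the two plus spins. The opposite rule gives a collection $\Gamma'_\delta$. We regard loops as unoriented, and compare paths and loops in the uniform distance modulo reparametrisation. Two collections are within distance $\epsilon$ if their loops can be partially matched so that partners are within distance $\epsilon$ and unmatched loops have diameter at most $\epsilon$.

By \cite[Theorem 1]{BH19}, $\Gamma_\delta$ converges in law to a nested $\CLE_3$ in $\Omega$, which we call $\Gamma$. By the same theorem, for every $\epsilon>0$ and with probability tending to one, each loop of $\Gamma'_\delta$ of diameter more than $\epsilon$ is within distance $\epsilon$ of a loop of $\Gamma_\delta$. The loops of $\Gamma$ are simple, avoid $\partial\Omega$ and have zero area, and only finitely many exceed any given diameter \cite{SW12}. From now on $\delta\to0$ along any sequence for which $(\Phi_\delta,\Gamma_\delta)$ converges jointly.

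An \emph{arc} of a loop collection is a path which runs along one of its loops, in either direction and at most once around. We also count constant paths as arcs. For a path $\gamma$ and $t>0$, let
\[
D_{\gamma,t}(\Gamma)=t\wedge\inf\{\dist(\gamma,a):a\text{ is an arc of }\Gamma\},
\]
where $\dist$ is the distance between paths. This is a $1$-Lipschitz function of the collection. We call the closed $t$-neighbourhood of $\gamma$ its \emph{support}, and only consider supports contained in $\Omega$. The variables $\Phi(f)$, $f\in C_c^\infty(\Omega)$, and $D_{\gamma,t}(\Gamma)$ will be called \emph{basic observables}. They generate the sigma-algebra of $(\Phi,\Gamma)$, since the loops are the non-constant closed arcs.

\begin{defn}[Local field]\label{def:local}
For open $U\subset\Omega$, let $\cF_U$ be the completed sigma-algebra generated by the products $\Phi(f)\Phi(g)$ with $f,g\in C_c^\infty(U)$, and by the variables $D_{\gamma,t}(\Gamma)$ with support in $U$. A \emph{local field} is a real random distribution $\cE$ on $\Omega$ such that $\cE(f)$ is $\cF_U$-measurable whenever $\supp f\subset U$.
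\end{defn}

Thus $\cF_U$ records $\Phi|_U$ up to a global sign, together with all the strands of $\Gamma$ in $U$. It does not record how the strands are joined outside $U$, which is not a local function of the spins. Local functions of $\Gamma$ alone, and local even functions of $\Phi$ alone, are special cases.

\begin{thm}[Non-existence of the energy field]\label{thm:main}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Every local field is almost surely equal to a deterministic distribution.
\item Let $\cE_\delta$ be real random distributions on $\Omega$ such that, for some $\eta_\delta\to0$ and every test function $f$, the variable $\cE_\delta(f)$ is an even function of the spins within distance $\eta_\delta$ of $\supp f$. If $(\Phi_\delta,\Gamma_\delta,\cE_\delta)$ converges in law to $(\Phi,\Gamma,\cE)$, then $\cE$ is independent of $(\Phi,\Gamma)$.
\end{enumerate}
\end{thm}

\begin{rem}
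In (b) the field may be an arbitrary non-linear, $\delta$-dependent and non-stationary function of the energies $\sigma_x\sigma_y$ at range $o(1)$. The limit need not be deterministic: as noted in \cite[\S1.2]{GK25}, the most obvious normalisation of the energy leads to white noise. The theorem shows that no local subtraction can uncover a field correlated with the model beneath this noise.
\end{rem}

To apply Theorem~\ref{thm:lattice}, we need to know that the scaling limit can be read off from the spins on a grid. By a \emph{$\lambda$-grid} we mean a grid of thickness one in $\delta\Z^2$ whose mesh $L$ is a power of $16$ with $\lambda/16<\delta L\le\lambda$.

For the interfaces we use the four-arm exponent. Four crossings of an annulus by $\Gamma_\delta$ force four spin arms of alternating signs, and this event has exponent $21/8$ by a theorem of Wu \cite{Wu18}. We only need the following consequence, in which the mesh is sent to zero first, so that the rule used at degree-four vertices plays no role \cite{BH19}. For every compact $K\subset\Omega$ there are $C$ and $b_0>0$ such that, for $0<a<b\le b_0$,
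\begin{equation}\label{eq:fourspin}
\limsup_{\delta\to0}\,\sup_{x\in K}\,\P_\delta\big(\Gamma_\delta\text{ crosses }\{a\le|z-x|\le b\}\text{ at least four times}\big)\le C(a/b)^{5/2}.
\end{equation}

\begin{lem}\label{lem:macro}
Let $\xi_\delta=\Phi_\delta(f)$ with $f\in C_c^\infty(\Omega)$, or let $\xi_\delta=D_{\gamma,t}(\Gamma_\delta)$. Then
\begin{equation}\label{eq:macro}
\lim_{\lambda\to0}\,\limsup_{\delta\to0}\,\sup_{\cG}\,\E_\delta\big[\Var_\delta(\xi_\delta\mid\cG)\big]=0,
\end{equation}
where the supremum runs over the sigma-algebras of all $\lambda$-grids.
\end{lem}

\begin{proof}
For small $\delta$, the variable $\xi_\delta$ depends only on the spins in a fixed compact subset of $\Omega$. We sum below over the $O(\lambda^{-2})$ cells $Q$ which meet this set.

For the magnetisation, we use the conditional independence of the cells, \eqref{eq:density}, and the bound $\E[\sigma_x\sigma_y]\le C(1+|x-y|)^{-1/4}$ on $\Z^2$ \cite{MW73}. They give
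\[
\E_\delta\big[\Var_\delta(\Phi_\delta(f)\mid\cG)\big]\le\sum_Q\E_\delta\big[\Phi_\delta(f\one_Q)^2\big]\le C\lambda^{-2}\lambda^{15/4}=C\lambda^{7/4}.
\]

Now let $\xi=D_{\gamma,t}(\Gamma_\delta)$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM13}, applied conditionally on $\cG$, gives
\begin{equation}\label{eq:ES}
\E_\delta\big[\Var_\delta(\xi\mid\cG)\big]\le\sum_Q\E_\delta\big[(\xi(\sigma^Q)-\xi(\sigma))_+^2\big].
\end{equation}
Let $x_Q$ be the centre of $Q$, and let $\hat Q=\{z:|z-x_Q|\le\lambda\}$. Let $\rho_Q$ be the supremum of the $\rho>\lambda$ such that $\Gamma_\delta$ crosses $\{\lambda\le|z-x_Q|\le\rho\}$ at least four times, with $\rho_Q=\lambda$ if there is none.

The configurations $\sigma$ and $\sigma^Q$ have the same loops disjoint from $\hat Q$, and the same excursions of loops away from $\hat Q$. For $\rho>\rho_Q$, at most one of these excursions reaches distance $\rho$ from $x_Q$. So in either configuration the loops meeting $\hat Q$ stay within distance $\rho$ of $x_Q$, with at most one exception. The exceptional loop consists of that excursion and of a path within distance $\rho$ of $x_Q$. The two collections are therefore within distance $2\rho$ of each other, and
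\[
|\xi(\sigma^Q)-\xi(\sigma)|\le2(\rho_Q\wedge t).
\]
Choose an arc $a$ of $\Gamma_\delta(\sigma)$ closest to $\gamma$, and let $\cS$ be the set of cells such that $\hat Q$ meets $a$. If $Q\notin\cS$, then $a$ is also an arc for $\sigma^Q$, so that $\xi(\sigma^Q)\le\xi(\sigma)$. Summing \eqref{eq:fourspin} over dyadic scales shows that $\E_\delta[(\rho_Q\wedge t)^{9/4}]\le C\lambda^{9/4}$ for all $Q$, once $\delta$ is small in terms of $\lambda$. By H\"older's inequality, the right-hand side of \eqref{eq:ES} is then at most
\[
4\Big(\sum_Q\E_\delta[(\rho_Q\wedge t)^{9/4}]\Big)^{8/9}\big(\E_\delta|\cS|\big)^{1/9}\le C\big(\lambda^2\,\E_\delta|\cS|\big)^{1/9}.
\]
Finally, $\lambda^2|\cS|$ is at most a constant times the area of the $2\lambda$-neighbourhood of $a$. For any $\epsilon>0$, either $a$ has diameter at most $\epsilon$, or it lies on a loop of diameter more than $\epsilon$. By the convergence of $\Gamma_\delta$, the upper limit as $\delta\to0$ of $\lambda^2\E_\delta|\cS|$ is thus at most
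\[
C(\epsilon+\lambda)^2+C\,\E\big[\text{area of the $3\lambda$-neighbourhood of the loops of $\Gamma$ of diameter at least $\epsilon/2$}\big].
\]
These loops are finitely many and have zero area. We conclude by letting $\lambda\to0$ and then $\epsilon\to0$.
\end{proof}

\begin{prop}\label{prop:decouple}
Let $K\subset\Omega$ be compact, and let $\psi_\delta$ be multiplicative functionals in $K\cap\delta\Z^2$ whose ranges tend to zero. Let $F$ be a bounded Lipschitz function of finitely many basic observables, and let $F_\delta$ be the same function evaluated at $(\Phi_\delta,\Gamma_\delta)$. Then $\Cov_\delta(\psi_\delta,F_\delta)\to0$.
\end{prop}

\begin{proof}
Fix a small $\lambda$. Apply Theorem~\ref{thm:lattice} with $16^k$ the mesh of a $\lambda$-grid, and with $j\ge0$ and $n\ge k$ as small as possible. As $\delta\to0$, the difference $n-k$ stays bounded while $n-j\to\infty$. So there are $\lambda$-grids, with sigma-algebras $\cG_\delta$, such that $\varphi_\delta=\E[\psi_\delta\mid\cG_\delta]$ has variance tending to zero under $\P$.

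The function $\varphi_\delta$ is obtained by averaging $\psi_\delta$ over the heat-bath kernels of the cells that meet $K$. Hence it also equals $\E_\delta[\psi_\delta\mid\cG_\delta]$, and it depends only on a fixed compact subset of $\Omega$. By \eqref{eq:density}, $\Var_\delta\varphi_\delta\to0$. Moreover,
\[
|\Cov_\delta(\psi_\delta,F_\delta)|\le|\Cov_\delta(\varphi_\delta,F_\delta)|+2\,\E_\delta\big[\Var_\delta(F_\delta\mid\cG_\delta)\big]^{1/2}.
\]
The first term tends to zero. Since $F$ is Lipschitz, \eqref{eq:macro} holds for $F_\delta$, so the upper limit of the second term tends to zero with $\lambda$.
\end{proof}

\begin{prop}\label{prop:constant}
Let $K\subset\Omega$ be compact and let $W$ be a complex random variable. Suppose that for every $\eta>0$ we can write $W$ as a finite product $\prod_iW_i$, where $|W_i|\le1$ and $W_i$ is $\cF_{U_i}$-measurable for some open $U_i\subset K$ of diameter at most $\eta$. Then $W$ is almost surely constant.
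\end{prop}

\begin{proof}
Take $\eta=1/m$. Each $W_i$ is a limit in $L^1$ of continuous functions of finitely many generators of $\cF_{U_i}$, with values in the closed unit disc. Since all factors are bounded by one, there is a product $\psi^m$ of such functions with $\E|W-\psi^m|\le1/m$.

Define $\psi^m_\delta$ by replacing $\Phi$ with $\Phi_\delta$, and each $D_{\gamma,t}(\Gamma)$ with $D_{\gamma,t}(\Gamma_\delta)\wedge D_{\gamma,t}(\Gamma'_\delta)$. Flipping the spins near the support exchanges the two terms of this minimum. So, for small $\delta$, the function $\psi^m_\delta$ is a multiplicative functional of range $1/m$ in $K\cap\delta\Z^2$. By the property of $\Gamma'_\delta$ recalled above, the minimum differs from $D_{\gamma,t}(\Gamma_\delta)$ by a quantity tending to zero in probability.

Let $F$ be as in Proposition~\ref{prop:decouple}. Then $\Cov_\delta(\psi^m_\delta,F_\delta)\to\Cov(\psi^m,F)$ as $\delta\to0$. Choose $\delta_m\to0$ so fast that the two sides differ by at most $1/m$ at $\delta=\delta_m$. Proposition~\ref{prop:decouple}, applied along this sequence, gives $\Cov(W,F)=0$. Such $F$ are dense in the square-integrable functions of $(\Phi,\Gamma)$, and $W$ is one of these functions. Hence $\Var W=0$.
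\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f\in C_c^\infty(\Omega)$, and let $K\subset\Omega$ be a compact neighbourhood of its support. For a smooth partition of unity $(\chi_i)$ made of functions with small supports,
\[
e^{i\cE(f)}=\prod_ie^{i\cE(f\chi_i)}.
\]
If $\cE$ is a local field, Proposition~\ref{prop:constant} shows that $e^{i\cE(f)}$ is constant. Applying this to $tf$ for all rational $t$, we find that $\cE(f)$ is constant. Letting $f$ range over a countable dense set proves (a).

For (b), use a partition of unity at scale $\eta_\delta+\delta$. It shows that $\psi_\delta=e^{i\cE_\delta(f)}$ is a multiplicative functional in $K\cap\delta\Z^2$ whose range tends to zero. By Proposition~\ref{prop:decouple} and the joint convergence, $\Cov(e^{i\cE(f)},F)=0$ for every test function $f$ and every bounded Lipschitz function $F$ of finitely many basic observables. Since $\cE$ is linear in $f$, this is independence.
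\end{proof}

\begin{rem}
Part (b) remains true if $\cE_\delta$ also depends on randomness independent of the spins, provided that the hypothesis holds for each value of this randomness. Indeed, Proposition~\ref{prop:decouple} applies to arbitrary sequences, so its conclusion is uniform over functionals of a given range, and one can condition on the extra randomness. This covers local functions of the FK configuration, which is obtained by opening the edges with $\sigma_x\sigma_y=1$ independently.
\end{rem}

\begin{expl}
The operator product expansion of two spins suggests defining the energy as a limit of $c_\eta(\Phi*\varrho_\eta)^2-T_\eta$, where $\varrho_\eta$ is a mollifier with support of size $\eta$, and the constant $c_\eta$ and the distribution $T_\eta$ are deterministic. A limit in probability of such fields is local, and hence deterministic, whatever the choice of $c_\eta$ and $T_\eta$. The same applies to renormalised counts of the loops of $\Gamma$ of diameter at most $\eta$, with arbitrary weights depending on the size and shape of the loop.
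\end{expl}

The argument of \cite{GK25} concerns the thermal perturbation. Proposition~\ref{prop:constant} shows that no symmetric local perturbation can be absolutely continuous, including perturbations with hard constraints.

\begin{cor}[Gibbs perturbations]\label{cor:gibbs}
Let $K\subset\Omega$ be compact and let $Z\ge0$ satisfy $\E Z=1$. Suppose that for every $\eta>0$ we can write $Z$ as a finite product of variables $Z_i\in[0,\infty)$, where $Z_i$ is $\cF_{U_i}$-measurable for some open $U_i\subset K$ of diameter at most $\eta$. Then $Z=1$ almost surely.
\end{cor}

\begin{proof}
For real $t$, the variable $\one_{Z>0}Z^{it}$ is the product of the variables $\one_{Z_i>0}Z_i^{it}$, so it is constant by Proposition~\ref{prop:constant}. Taking $t=0$ gives $Z>0$ almost surely. The other values of $t$ then show that $\log Z$ is constant.
\end{proof}

\subsection{Dropping the symmetry assumption}

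If $\cF_U$ is enlarged to include the sign of $\Phi|_U$, then Theorem~\ref{thm:main} and Corollary~\ref{cor:gibbs} fail, as $\Phi$ and $e^{\Phi(f)}/\E e^{\Phi(f)}$ show. We conjecture that these are essentially the only counterexamples, in the sense that every field which is local for the enlarged sigma-algebras is an affine function of $\Phi$. We do not prove this. What is missing is an analogue of Lemma~\ref{lem:even} for odd functions, after subtracting a suitable multiple of the local magnetisation. Conformal field theory predicts that the remainder has exponent $9/8$, which lies on the favourable side of the threshold $1$ treated here.

\end{document}
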